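\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{problem}[theo]{Problem}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sur}{\operatorname{sur}}
\numberwithin{equation}{section}

\title{Ore's Conjecture on Critical Graphs Holds for Large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In 1957 Dirac asked for the minimum number of edges in a $(k+1)$-critical graph with $n$ vertices. We determine this number for every $n$ when $k$ is sufficiently large. If $n=qk+p+1$ with $1\le p\le k$ and $n\neq k+2$, it equals $\frac12\big(kn+q(k-2)+(p-1)(k-p)\big)$. This proves Ore's conjecture of 1967 for all sufficiently large $k$.
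\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple. We write $|H|$ and $e(H)$ for the numbers of vertices and edges of a graph $H$, and $N(v)$ and $N[v]$ for the open and closed neighborhoods of a vertex $v$. A vertex \emph{misses} the vertices to which it is not adjacent, and it is \emph{complete} to a set if it is adjacent to all of its elements. Vertices with equal closed neighborhoods are \emph{twins}. A \emph{coloring} is a proper coloring with $k$ colors, and \emph{colorable} means $k$-colorable.

\subsection{Critical graphs and the theorems of Dirac and Gallai}

Let $k\ge3$. A graph is \emph{$(k+1)$-critical}, or simply \emph{critical}, if it is not colorable while all its proper subgraphs are. Its minimum degree is at least $k$. Vertices of degree exactly $k$ are \emph{low}, and a \emph{low clique} is a clique of low vertices. Critical graphs with $n$ vertices exist exactly when $n\ge k+1$ and $n\ne k+2$. Let $m_k(n)$ be their minimum number of edges. The problem of finding $m_k(n)$ goes back to Dirac, who strengthened Brooks's theorem as follows.

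\begin{theo}[Dirac \cite{Dirac}]
If $n>k+2$, then $2m_k(n)\ge kn+k-2$.
\end{theo}

Gallai solved the problem for $n\le 2k+1$.

\begin{theo}[Gallai \cite{Gallai}]\label{Gallai}
If $n=k+p+1$ with $2\le p\le k$, then $2m_k(n)=kn+(k-2)+(p-1)(k-p)$. Equivalently, $m_k(n)=\binom n2-p^2-1$.
\end{theo}

Kostochka and Stiebitz \cite{KS1} added the value $m_k(2k+2)=(k+1)^2-3$. Dirac's bound was extended to list coloring by Kostochka and Stiebitz \cite{KS2}, and to DP-coloring, with a description of the extremal graphs, by Bernshteyn and Kostochka \cite{BK}. See \cite{BCKX,Bradshaw} for later bounds in those settings.

\subsection{Ore's conjecture}

The Haj\'os construction with $K_{k+1}$ shows that $m_k(n+k)\le m_k(n)+\binom{k+1}2-1$. Ore conjectured that this is always optimal (see also \cite[Problem 5.3]{JT}).

\begin{conj}[Ore \cite{Ore}]\label{Ore}
If $n\ge k+1$ and $n\ne k+2$, then $m_k(n+k)=m_k(n)+\binom{k+1}2-1$.
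\end{conj}

The main progress on this conjecture is due to Kostochka and Yancey.

\begin{theo}[Kostochka--Yancey \cite{KY1}]\label{KY}
Every critical graph $H$ satisfies
\[e(H)\ge1+\Big(\frac{k+1}2-\frac1k\Big)(|H|-1).\]
If equality holds, then $H$ has a low clique of size $k-1$.
\end{theo}

The second sentence combines the description of the extremal graphs in \cite{KY2} with a lemma of Gould, Larsen, and Postle \cite[Section 3]{GLP}. The papers \cite{KY1,KY2} determine $m_k(n)$ when $n\equiv1\pmod k$, when $k\in\{3,4\}$, and for three further residue classes with $k\in\{5,6\}$. For each $k$, they also give the recurrence in Conjecture~\ref{Ore} for all but $O(k^3)$ values of $n$. This does not determine $m_k(n)$ in the other residue classes, where the two bounds differ by up to about $k^2/8$.

\subsection{The results of this paper}

\begin{theo}\label{main}
There is $k_0$ such that the following holds for all $k\ge k_0$. If $G$ is a $(k+1)$-critical graph with $m$ edges and $n=qk+p+1$ vertices, where $1\le p\le k$, then
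\[2m\ge kn+q(k-2)+(p-1)(k-p).\]
\end{theo}

The bound is attained for $n\le2k+2$ by the results above, and hence for every admissible $n$ by the Haj\'os construction.

\begin{corl}
For $k\ge k_0$, Conjecture~\ref{Ore} is true, and Theorem~\ref{main} gives $m_k(n)$ exactly for all $n\ge k+1$ with $n\ne k+2$.
\end{corl}

Besides Theorems~\ref{Gallai} and~\ref{KY}, we use two results. The first follows from the main technical theorem of Kelly and Postle \cite{KP} by taking all lists equal. Here $\omega(v)$ is the size of a largest clique containing $v$.

\begin{theo}[Kelly--Postle \cite{KP}]\label{KP}
There is a constant $C_0$ such that, for large $k$, every critical graph satisfies $\sum_v(\deg(v)+1-\omega(v))\le C_0\sum_v(\deg(v)-k+\log^{10}k)$.
\end{theo}

\begin{theo}[Haxell \cite{Haxell}]\label{Haxell}
If the vertices of a graph of maximum degree at most $d$, where $d\geq1$, are partitioned into sets of size at least $2d$, then some independent set meets all of these sets.
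\end{theo}

Contracting a colored subgraph and cloning a vertex are ideas from the potential method of \cite{KY1}; see also \cite{KY2,GLP}, where cores, quasi-edges, and edge additions appear. Lemma~\ref{ABZ} adapts an argument of Aharoni, Berger, and Ziv \cite{ABZ}. Permuting colors across an edge cut is a classical device (see \cite{Toft}), and Lemma~\ref{frozen} is in the spirit of frozen variables in random constraint satisfaction.

\section{Proof of Theorem~\ref{main}: first observations}

\subsection{Set-up and notation}

Suppose that the bound fails for infinitely many $k$. Asymptotic notation refers to $k\to\infty$, and we pass to subsequences freely. Put $c=1/1000$. Residues modulo $k$ are taken in $\{0,\dots,k-1\}$.

Define $f\colon\mathbb Z\to\mathbb Z$ by $f(j)=kj-\binom j2-1$ for $1\le j\le k$ and $f(j+k)=f(j)+f(k)$. Then $f(1-x)=-\binom x2$ for $1\le x\le k$. For a graph $H$, put
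\[\ex(H)=e(H)-1-f(|H|-1),\]
and let $p(H)$ and $s(H)$ be the residues of $|H|-1$ and $1-|H|$. Theorem~\ref{main} says that critical graphs have $\ex(H)\ge0$. Direct computation gives
\begin{equation}\label{degsum}
2e(H)-k|H|\le|H|+k\min\{p(H),s(H)\}+2\ex(H).
\end{equation}

Let $q$ be least such that some critical $H$ with $qk+2\le|H|\le qk+k+1$ has $\ex(H)<0$. By Theorem~\ref{Gallai}, $q\ge2$. Critical graphs with order in this range are \emph{large}, and those with fewer vertices are \emph{small}. Let $-\delta_0<0$ be the least value of $\ex$ on large graphs. The \emph{surplus} $\sur(H)$ is $\ex(H)$ if $H$ is small and $\ex(H)+\delta_0$ if $H$ is large. It is a nonnegative integer. Large graphs of surplus $0$ are \emph{worst}.

If some worst graph $H$ has $p(H)\le k^c$, let $G$ be a worst graph of minimum order. Otherwise let $G$ be a worst graph of maximum order. Put $V=V(G)$, $n=|G|$, $m=e(G)$, $p=p(G)$, and $s=s(G)$. By Theorem~\ref{KY}, $p\ge1$, so $n=qk+p+1$ and $p+s=k$. Everything we prove about $G$ holds for all worst graphs of order $n$.

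The \emph{defect} of a list of integers is $D(j_1,\dots,j_r)=\sum f(j_i)-f(\sum j_i)$. It depends only on their residues.

\begin{lemma}\label{defect}
Let $p_i,s_i,\bar p,\bar s$ be the residues of $j_i,-j_i,\sum j_i,-\sum j_i$, and let $D$ be the defect.
\begin{enumerate}
\item[\rm(i)] For $1\le a,b<k$, the defect $D(a,b)$ is $ab-1$ if $a+b\le k$, and $(k-a)(k-b)$ otherwise. Hence $D\ge0$, and merging terms does not increase $D$.
\item[\rm(ii)] If $D<k-\bar s-2$, then $\sum s_i=\bar s$ and $D=\sum_{i<i'}s_is_{i'}$.
\item[\rm(iii)] If $D<k-\bar p-2$, then $\sum p_i=\bar p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is a computation. For (ii), add the $s_i$ one at a time modulo $k$. If $\sum s_i\ge k$, the last overflow adds residues $a,b$ with $k\le a+b\le k+\bar s$. By (i), this merge has defect $(k-a)(k-b)-1\ge k-\bar s-2$. If there is no overflow, the formula follows from $f(-j)=-\binom{j+1}2$. Part (iii) is proved in the same way.
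\end{proof}

\subsection{Chains}

Let $H$ be critical with $|H|\le n$, and let $\varnothing\ne U\subsetneq V(H)$. A \emph{step} from $U$ is made as follows. Color $H[U]$, identify each nonempty color class to one vertex, and make the new vertices pairwise adjacent. The resulting graph is not colorable, so we may choose a critical subgraph $W$, called the \emph{piece}. Its new vertices form the \emph{core}, which we also regard as a set of colors. Its other vertices form a set $T$. Both sets are nonempty, and the step leads to $U\cup T$.

For each edge of $W$ meeting $T$, fix an edge of $H$ from which it comes, and call that edge \emph{used}. The other edges of $H[U\cup T]$ that meet $T$ are \emph{lost}. A low vertex of $H$ in $T$ has all its edges used.

A \emph{chain} is a sequence of steps $U_0\subsetneq\dots\subsetneq U_\ell=V(H)$, possibly with $\ell=0$. We denote its pieces by $W_1,\dots,W_\ell$ and their core sizes by $x_1,\dots,x_\ell$. If $\lambda'$ counts the lost edges and the nonadjacent pairs within cores, then
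\begin{equation}\label{count}
e(H)=e(H[U_0])+\sum_{i=1}^\ell\big(\ex(W_i)+1+f(|W_i|-1)+f(1-x_i)\big)+\lambda'.
\end{equation}

Most chains start with an additional critical piece $W_0$, obtained in one of three ways.

\medskip\noindent\emph{Reduction.} A \emph{$b$-reduction} is a critical graph $W_0$ on a set $U_0\subseteq V(H)$ that has at most $b$ edges not in $H$, and has fewer vertices or fewer edges than $H$. It is a \emph{$b$-split} if $U_0\ne V(H)$, and a \emph{star} split if, moreover, its new edges share a vertex. Every reduction of $G$ is a split.

\medskip\noindent\emph{Identification.} Identify two nonadjacent vertices $a,a'$, and let $W_0$ be a critical subgraph of the result. It contains the new vertex, and $U_0$ consists of its other vertices together with $a,a'$. Every coloring of $H[U_0]$ gives $a$ and $a'$ different colors.

\medskip\noindent\emph{Cloning.} Let $L$ be the twin class of a vertex $v$, and let $y\in N(v)\setminus L$. Delete the edges between $y$ and $L$, and add a vertex $y^*$ complete to $N[v]\setminus\{y\}$. This graph is not colorable: otherwise $|L|$ of the colors on $L\cup\{y^*\}$ would differ from that of $y$, giving a coloring of $H$. Let $W_0$ be a critical subgraph. It contains $L\cup\{y^*\}$, since otherwise it is isomorphic to a proper subgraph of $H$. Put $U_0=V(W_0)\setminus\{y^*\}$. There are two cases.
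\begin{enumerate}
\item[(C1)] $y\in V(W_0)$. Then $\deg(y)\ge k+|L|$, and $|L|$ edges of $H[U_0]$ are absent from $W_0$.
\item[(C2)] $y\notin V(W_0)$. Then renaming $y^*$ as $y$ gives a critical graph on a subset of $V(H)$, with at most $e(H)+\deg(v)-\deg(y)$ edges, whose new edges join $y$ to $N(v)$.
\end{enumerate}

In all three constructions, the edges of $H[U_0]$ that are not used by $W_0$ are also called lost. Let $\lambda$ be their number plus $\lambda'$. Let $D$ be the defect of the numbers $|W_i|-1$ for $i\ge0$ and $1-x_i$ for $i\ge1$.

\begin{lemma}\label{master}
Put $\beta=b$ for a $b$-reduction, $\beta=s(H)+1$ for an identification, and $\beta=\deg(v)-k+\max\{p(H),1\}$ for a cloning. Then
\begin{equation}\label{M}
\sum_{i=0}^\ell\sur(W_i)+\ell+\lambda+D\le\sur(H)+\beta.
\end{equation}
The inequality is strict if $H$ is large and all pieces are small. There is one exception: if cloning in a small graph gives a large $W_0$, then \eqref{M} holds with $\sur(W_0)$ replaced by $-k/2$.
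\end{lemma}
\begin{proof}
The numbers that define $D$ add up to $|H|-1$, $|H|-2$, and $|H|$ in the three cases. So \eqref{count} gives \eqref{M} with $\ex$ in place of $\sur$. Two pieces have at most $n+k+1<2(qk+2)$ vertices together, so at most one piece is large. If $H$ is small, a large piece occurs only in the exceptional case. It then has $qk+2$ vertices, and Theorem~\ref{KY} gives $\ex(W_0)\ge-k/2$.
\end{proof}

\begin{lemma}\label{transfer}
Let $K$ be a clique in a piece of a chain started by a $b$-reduction or by an identification (with $b=0$). After removing at most $\sum x_i+2(\lambda+b)+1$ vertices, $K$ is a clique of $H$ whose vertices have the same degrees in $H$ as in the piece.
\end{lemma}
\begin{proof}
Remove the vertices created by identifications and the ends of lost or new edges. A later step $i$ uses edges at no more than $x_i$ of the remaining vertices, since they have distinct colors. Remove these as well.
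\end{proof}

\subsection{Splits, cliques, and cuts}

\begin{lemma}\label{nosplit}
The graph $G$ has no $1$-split.
\end{lemma}
\begin{proof}
Otherwise \eqref{M} shows that $D=0$ and that some piece $W$ is worst. Since $|W|<n$, we have $1\le p(W)<p$, so a second term of the defect has nonzero residue. Lemma~\ref{defect}(i) forces $p(W)=1$ and $p=2$. This contradicts the choice of $G$.
\end{proof}

Suppose that $u,v$ are adjacent low vertices of a critical graph, and that $w\in N(u)\setminus N[v]$. Delete $u$ and $v$, and join $w$ to $N(v)\setminus N[u]$. Any coloring of this graph would extend to $u$ and $v$. Thus
\begin{equation}\label{nontwin}
\text{adjacent low non-twins $u,v$ give a star $|N(v)\setminus N[u]|$-split.}
\end{equation}

\begin{lemma}\label{clique}
Suppose that $G$ has no star $b$-split. Let $Q$ be a clique of size at least $k+1-b$ with $d\ge1$ low vertices. Then these vertices are twins, and the other vertices of $Q$ have degree at least $k+d$. Moreover $d\le p$, and $d<p$ if $p>k^c$. In particular, this holds for every $k$-clique with a low vertex.
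\end{lemma}
\begin{proof}
By \eqref{nontwin}, the low vertices of $Q$ lie in the twin class $L$ of a vertex $v$. Take any $y\in Q\setminus L$, or any $y\in N(v)\setminus L$ if $Q\subseteq L$. By \eqref{nontwin}, $y$ is not low. Clone. Case (C2) would give a star $b$-split, so (C1) holds and $\deg(y)\ge k+d$. Now \eqref{M} gives $d\le\lambda\le p$. Equality makes $W_0$ a worst graph of order $n+1$, which is impossible if $p>k^c$.
\end{proof}

\begin{lemma}\label{common}
Let $uw$ be an edge, and suppose that distinct vertices $a,a'\notin\{u,w\}$ have the same color in some coloring of $G-uw$. Then at least $p-1$ neighbors of $u$ are not common neighbors of $a$ and $a'$.
\end{lemma}
\begin{proof}
Identify $a$ and $a'$. The piece $W_0$ contains $uw$, so $u$ has at least $k$ neighbors in it. Each of them that is a common neighbor of $a,a'$ accounts for a lost edge. By \eqref{M}, $\lambda\le s+1$.
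\end{proof}

\begin{lemma}\label{cut}
If $V$ is partitioned into sets $V_1,V_2$ of size at least $2$, then at least $2k-2$ edges join $V_1$ to $V_2$.
\end{lemma}
\begin{proof}
Suppose not. Let $\phi_1,\phi_2$ be colorings of the two sides. No permutation of the colors makes them compatible. By Hall's theorem, there are $a$ classes of $\phi_1$ and $k+1-a$ classes of $\phi_2$ that are pairwise joined by edges. Hence $a\in\{1,k\}$: a class on one side sees all colors on the other.

Say that for one pair of colorings this class belongs to $\phi_1$. Then $\phi_1$ has fewer than $k$ colors on the ends of the cut, so the same alternative holds for $\phi_1$ and every $\phi_2$. Thus no class of any $\phi_2$ meets $k$ cut edges, and the same alternative holds for all pairs. The class in question is the unique class of $\phi_1$ meeting at least $k$ cut edges.

Fix $\phi_2$. One of its classes meets exactly one cut edge. The end $z\in V_1$ of that edge lies in the distinguished class of every $\phi_1$. So replacing a cut edge $uv$, where $u\in V_1\setminus\{z\}$, by $zv$ leaves the graph non-colorable. By Lemma~\ref{nosplit}, the new graph is again worst and of order $n$. Repeating this, we obtain a critical graph with a cut vertex $z$, which is impossible.
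\end{proof}

\subsection{Partitions into cliques}

For a critical graph $H$, put $\Gamma=C_0(2e(H)-k|H|+|H|\log^{10}k)$.

\begin{lemma}\label{partition}
The set $V(H)$ can be partitioned into cliques with at most $\Gamma$ edges between them. If $\Delta=4\sqrt\Gamma\le k/100$, then there is also a partition into a set $Y$ and cliques $S_1,\dots,S_t$ such that $|Y|\le\Delta$, $\sum(k-|S_i|)\le\Delta$, and each vertex of $S_i$ has at most $\Delta$ neighbors outside $S_i$.
\end{lemma}
\begin{proof}
Repeatedly remove a largest clique. If $v$ lies in the clique $S$ and has $d$ neighbors in earlier cliques, then $\omega(v)\le|S|+d$. So $v$ has at most $\deg(v)+1-\omega(v)$ neighbors in later cliques, and Theorem~\ref{KP} applies. For the second statement, move to $Y$ the at most $\Delta/4$ vertices with at least $\Delta/2$ neighbors in other cliques. Then use that a clique $S$ is left by at least $|S|(k+1-|S|)$ edges.
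\end{proof}

\begin{lemma}\label{ABZ}
Let a graph be partitioned into a colored set $Y$ and cliques $S_1,\dots,S_t$. Suppose that each $v\in S_i$ has at most $\Delta$ neighbors outside $S_i$, not counting vertices of $Y$ that are complete to $S_i$, where $\Delta\geq1$. Call a color \emph{open} for $S_i$ if at least $5\Delta$ vertices of $S_i$ have no neighbor of that color in $Y$.
\begin{enumerate}
\item[\rm(i)] Suppose that the coloring has been partially extended, and that $S_1$ has an uncolored vertex. Let a color $a$ be absent from $S_1$, open for $S_1$, and open for every $S_i$ on which it appears. Then the cliques can be recolored so that $S_1$ gains the color $a$ and no other set of colors changes.
\item[\rm(ii)] If each $S_i$ has at least $|S_i|$ open colors, then the coloring extends to the whole graph.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z_1\in S_1$ be uncolored, and let $z_i$ be the vertex of color $a$ in $S_i$ whenever there is one. A \emph{candidate} for $z_i$ is a vertex of $S_i$ that has no neighbor of color $a$ in $Y$, and whose color, if any, is on no neighbor of $z_i$ outside $S_i$. Each $z_i$ has at least $4\Delta$ candidates. Join candidates for distinct $z_i,z_j$ if they are adjacent, or if they have equal colors and $z_iz_j$ is an edge. This graph has maximum degree at most $2\Delta$, so Theorem~\ref{Haxell} gives independent candidates $u_i$. Move the color of $u_i$, if any, to $z_i$, and give $u_i$ the color $a$. This proves (i), and (ii) follows by repetition.
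\end{proof}

\begin{lemma}\label{local}
Let $H\ne K_{k+1}$ be critical with $|H|\le n$. Suppose that a clique $S$ is left by at most $j|S|$ edges, where $\log k\le j\le k^{1/20}$. Then $H$ has an $o(k)$-reduction. If also $p(H)\le k/4$ and $\sur(H)\le k/8$, then $H$ has a $2j^{12}$-reduction.
\end{lemma}
\begin{proof}
We have $|S|\ge k+1-j$. Put $r=\lceil j^3\rceil$. Call a vertex of $S$ \emph{typical} if it has at most $r$ neighbors outside $S$; all but $k/j^2$ are typical. Call a vertex outside $S$ \emph{heavy} if it misses at most $r$ typical vertices, and \emph{light} otherwise. There are at most $2j$ heavy vertices. The set $S^*$ of typical vertices adjacent to all of them has size $k-o(k)$.

Fix $r+1$ vertices of $S^*$. For each light neighbor $w$ of one of them, choose $r+1$ typical vertices missed by $w$, and join $w$ to all their neighbors outside $S$. This adds at most $2j^{12}$ edges. Now delete all edges between $S^*$ and light vertices. We claim that the new graph is not colorable.

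Suppose that in a coloring of it, $u\in S^*$ has the same color $a$ as a light neighbor. No heavy vertex has color $a$. So, by construction, there are $r+1$ typical vertices with no outside neighbor of color $a$ in $H$. One of them has a color that is on no outside neighbor of $u$. Swapping its color with that of $u$ removes the conflict and creates none. Repeating this would color $H$, which proves the claim.

If more than $2j^{12}$ edges were deleted, we have a reduction. Otherwise $k-o(k)$ vertices of $S^*$ have no light neighbor. They are twins, and their closed neighborhood consists of $S$ and the heavy vertices. It has at least $k+1$ vertices, so adding $2j(r+k/j^2+2j)=o(k)$ edges creates $K_{k+1}$. If all vertices of $S$ are typical, then $2j(r+2j)$ edges suffice. Otherwise clone with this twin class and an atypical $y\in S$. Under the extra hypotheses, (C1) contradicts Lemma~\ref{master}, and (C2) gives a $2j$-reduction.
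\end{proof}

\section{Graphs close to the Kostochka--Yancey bound}

Fix a sufficiently small absolute constant $\gamma>0$. In this section $H$ is critical, $|H|\le n$, and
\[\kappa=\kappa(H)=\sur(H)+s(H)\le\gamma k.\]

\subsection{Large low cliques}

A pair of nonadjacent vertices is \emph{good} if it has a low common neighbor or at least $k/2$ common neighbors.

\begin{lemma}\label{goodpair}
A chain started by identifying a good pair has $\ell\ge1$,
\[\sum_{i\ge0}s(W_i)+\sum_{i\ge1}(x_i-1)=s(H)+1,\qquad\text{and}\qquad\sum_{i\ge0}\kappa(W_i)+(\ell-1)+\lambda\le\kappa.\]
If $s(H)=0$ or $H=G$, then $s(W_0)=0$.
\end{lemma}
\begin{proof}
Some core, say in step $h$, contains the colors of both vertices of the pair. Indeed, a low common neighbor is not in $W_0$ and has all its edges used later. In the other case, the absence of such a core would give $\lambda\ge k/2$, contrary to \eqref{M}.

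In \eqref{count}, write $f(1-x_h)=f(2-x_h)-(x_h-1)$. Let $D'$ be the defect with $1-x_h$ replaced by $2-x_h$. Its terms add up to $|H|-1$, so as in Lemma~\ref{master},
\begin{equation}\label{M2}
\sum\sur(W_i)+(\ell-1)+\lambda+D'\le\sur(H)+x_h-2.
\end{equation}
If $d=x_h-2-s(H)$ is positive, then Lemma~\ref{defect}(i) gives $D'\ge d(k+2-x_h)-1$. Hence $D'-(x_h-2)\ge k-2s(H)-3$, which is too large. So $x_h-2\le s(H)$, and Lemma~\ref{defect}(ii) gives the equality. It implies $\sum s(W_i)\le s(H)-(x_h-2)$. This and \eqref{M2} give the inequality and settle the case $s(H)=0$.

Let $H=G$. A large graph with fewer than $n$ vertices has $s(\cdot)>s$, so all pieces are small and \eqref{M2} is strict. Thus $s(W_0)(x_h-2)\le D'<x_h-2$.
\end{proof}

\begin{lemma}\label{lowclique}
The graph $H$ has a low clique of size at least $k-1-14\kappa$. If $H\ne K_{k+1}$, it has two disjoint low cliques of size at least $k-4-18\kappa$.
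\end{lemma}
\begin{proof}
We prove the first statement by induction on $|H|+e(H)$. The case $\kappa=0$ is Theorem~\ref{KY}, so let $\kappa\ge1$. We first find a good pair.

Suppose that $|H|\ge k^{1.99}$. By \eqref{degsum} and Lemmas~\ref{partition} and~\ref{local}, $H$ has an $o(k)$-reduction. In a chain from it, \eqref{M} and Lemma~\ref{defect}(ii) give $\sum\kappa(W_i)+\sum x_i+\lambda\le\kappa+o(k)$. If $\ell=0$, then $\kappa(W_0)<\kappa$. In any case some piece has $\kappa(W_i)\le\gamma k$. By induction and Lemma~\ref{transfer}, $H$ has a low vertex, and hence a good pair.

Suppose that $|H|<k^{1.99}$. The second part of Lemma~\ref{partition} applies. If there is no good pair, then the vertices of $Y$ with at least $k/2$ neighbors in $S_i$ form a clique together with $S_i$. So there are at most $k-|S_i|$ of them. Give distinct colors to the vertices of $Y$. Then Lemma~\ref{ABZ}(ii) colors $H$, a contradiction.

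Now identify a good pair. By Lemma~\ref{goodpair}, some piece has $\kappa(W_i)\le\kappa/2$. It has a low clique of size $k-1-7\kappa$, and Lemma~\ref{transfer} removes at most $4\kappa+3\le7\kappa$ of its vertices. This proves the first statement. For the second, identify a good pair and apply the first statement to both $W_0$ and $W_\ell$.
\end{proof}

\subsection{Leaves}

Call $H$ \emph{tight} if, in addition, $s(H)=0$. Then $H$ is small and $\kappa=\ex(H)$. A \emph{quasi-edge} of $H$ is a set $P$ such that identifying two nonadjacent vertices in a spanning subgraph of $H[P]$ gives a critical graph $W_P$ with $s(W_P)=0$. By Lemma~\ref{goodpair}, any two nonadjacent neighbors of a low vertex $v$ give a quasi-edge that contains them and avoids $v$.

\begin{lemma}\label{quasi}
Let $H$ be tight, and let $P_1,\dots,P_j$ be quasi-edges with a common vertex, where $j\le3$. Let $J_i$ be the set of vertices lying in at least $i$ of them. Take a chain from each of $J_1,\dots,J_j$. Then the sum of $x-1$ over all core sizes $x$ in these chains is at most $j$. If $j=1$, then also $\ell\ge1$ and $\ex(W_{P_1})+\ell+\lambda\le\kappa+1$.
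\end{lemma}
\begin{proof}
We have $\sum|J_i|=\sum|P_i|$ and $\sum e(H[J_i])\ge\sum e(H[P_i])$. Add the $j$ instances of \eqref{count}. The arguments of $f$ in them add up to $-j$ modulo $k$. Writing $\ell,\lambda,D$ for the totals, we get
\[\sum\ex(W_{P_i})+\ell+\lambda+D\le j\kappa+\binom{j+1}2.\]
Now apply Lemma~\ref{defect}(ii). Finally, $P_1\ne V(H)$ because the orders differ modulo $k$.
\end{proof}

A \emph{leaf} of a tight graph is a $k$-clique in which all but $20(\kappa+1)$ vertices are low and all degrees are at most $k+\kappa$.

\begin{lemma}\label{twoleaves}
A tight graph $H\ne K_{k+1}$ with no $1$-split has two disjoint leaves.
\end{lemma}
\begin{proof}
We first show that every quasi-edge $P$ contains a leaf. We may take $P$ minimal. By Lemma~\ref{quasi}, $W=W_P$ is tight and $\ex(W)\le\kappa$. Let $r$ be its identified vertex, and let $v\ne r$ lie in a low clique of $W$ of size at least $k-1-14\kappa$. Each nonadjacent pair in $N_W(v)$ gives a quasi-edge of $W$, which contains $r$ by minimality.

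Apply Lemma~\ref{quasi} in $W$ to these quasi-edges. Note that if $v$ has $d$ neighbors in $J_i$, then the step that adds $v$ has a core of size at least $d$. The case $j=1$ shows that if $r\in N_W(v)$, then every nonadjacent pair in $N_W(v)$ contains $r$. In any case these pairs have a common vertex. Otherwise some $j\in\{2,3\}$ of them have none. Then $v$ has at least $2j$ neighbors in $J_1,\dots,J_{j-1}$ in total, and the sum in Lemma~\ref{quasi} is at least $j+1$.

So deleting one vertex from $N_W[v]$ leaves a $k$-clique $K$ that avoids $r$. By Lemmas~\ref{quasi} and~\ref{transfer}, at most $16\kappa+6$ of its vertices are not low in $H$. The low ones are twins by \eqref{nontwin}. Let $y\in K$ be any other vertex, and clone. Case (C1) contradicts Lemma~\ref{master}. In case (C2) the new graph spans $H$, since there is no $1$-split. Hence $\deg(y)\le k+\kappa$, and $K$ is a leaf.

Since $H$ has a low vertex, it has a leaf $K$. A quasi-edge obtained from a low vertex of $K$ avoids all its twins, and it contains a leaf $K'$. A vertex of $K\cap K'$ would have degree greater than $k+\kappa$.
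\end{proof}

We say that $H$ is \emph{rooted} at $r$ if $H-r$ is a subgraph of $G$. In a chain in $G$, a piece is rooted if its core has size $1$, or if it comes from a star split, an identification, or a cloning.

\begin{corl}\label{leaf}
Let $H$ be tight.
\begin{enumerate}
\item[\rm(i)] If $H$ is rooted at $r$, then it has a leaf avoiding $r$.
\item[\rm(ii)] If $H\ne K_{k+1}$, then $V(H)$ can be partitioned into two sets of size at least $k$ with at most $k+20\kappa(\kappa+1)$ edges between them.
\end{enumerate}
\end{corl}
\begin{proof}
Use induction on $|H|$. By Lemma~\ref{twoleaves}, we may assume that $H$ has a $1$-split. In a chain from it, all cores have size $1$, all pieces are tight, and $\ex(W_\ell)+\lambda\le\kappa$.

For (i), the split contains $r$ by Lemma~\ref{nosplit}. So $W_\ell$ is rooted at its core, and a leaf of $W_\ell$ avoiding the core is a leaf of $H$. For (ii), take a partition of $W_\ell$ given by induction, or separate the core from the rest if $W_\ell=K_{k+1}$. Then replace the core by $U_{\ell-1}$. This adds at most $\lambda$ edges to the cut.
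\end{proof}

\section{Cheap splits and small cuts}

\subsection{Outline of the proof}

Call a split of $G$ \emph{cheap} if it is an $o(p)$-split. Suppose first that $p>k^c$. In Section~\ref{sec:nocheap} we use leaves to show that $s=\Omega(k)$ and that $G$ has no cheap split. We then produce one. For $n\ge k^{2-c/100}$ this is done by Lemma~\ref{local}. For smaller $n$ it is done in Section~\ref{sec:sublinear} if $p=o(k)$, and in Section~\ref{sec:linear} otherwise.

When $p\le k^c$, our splits need not be cheap. In Section~\ref{sec:finish} we show that $G$ then has an edge cut forbidden by Lemma~\ref{cut}.

\subsection{There are no cheap splits}\label{sec:nocheap}

Assume that $p>k^c$. Consider a chain of maximum length from a cheap $b$-split. By \eqref{M} and Lemma~\ref{defect}(ii),
\begin{equation}\label{cheap}
\sum_{i\ge0}s(W_i)+\sum_{i\ge1}(x_i-1)=s,
\end{equation}
and $D$ is the sum of the pairwise products of the summands in \eqref{cheap}. In particular all pieces are small, and $\sum\ex(W_i)+\ell+\lambda+D<b$. Put $U=U_{\ell-1}$ and $T=V\setminus U$. By maximality, we may redo the last step with any coloring of $G[U]$. A \emph{boundary vertex} is a vertex of $U$ with a neighbor in $T$.

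\begin{lemma}\label{last}
If $s(W_\ell)=0$, then there is no clique $Y\subseteq U$ of size $x_\ell-1$ whose colors lie in the last core and appear on no other boundary vertex. In particular, $x_\ell\ne1$.
\end{lemma}
\begin{proof}
Otherwise $W_\ell$ is rooted, and Corollary~\ref{leaf} gives a leaf inside $T\cup Y$. At most $s$ of its vertices lie in $Y$. The others have degree $k+o(p)$ in $G$, and at least $p-o(p)$ of them are low. But Lemma~\ref{clique} requires $s+1$ vertices of degree at least $k+p-o(p)$.
\end{proof}

\begin{lemma}\label{generic}
Let $K\subseteq U$ be a $k$-clique whose set $L$ of low vertices has size at least $p/2$, and suppose that the neighbor $z$ of $L$ outside $K$ lies in $U$. Let $Y\subseteq K\setminus L$ consist of vertices with $o(p)$ neighbors in $U\setminus K$. Suppose that in every coloring of $G[U]$, fewer than $p/4$ colors of $L$ appear on boundary vertices. Then in some coloring, each vertex of $Y$ whose color differs from that of $z$ shares its color with no other boundary vertex.
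\end{lemma}
\begin{proof}
Fix a coloring. Let $Y'$ consist of the vertices of $Y$ not colored like $z$, and let $\mathcal C$ be the set of colors on $L\cup Y'$. Any set of at most $\lceil p/4\rceil$ colors of $\mathcal C$ can be moved onto $L$: recolor $Y'$ greedily with the other colors of $\mathcal C$, and put the rest on $L$. Hence fewer than $p/4$ colors of $\mathcal C$ appear on boundary vertices outside $K$. Move all of these onto $L$.
\end{proof}

\begin{lemma}\label{penult}
The piece $W_{\ell-1}$ is not both tight and rooted.
\end{lemma}
\begin{proof}
Otherwise take a leaf $K$ avoiding the root. In $G[U]$, its vertices have degree at most $k+o(p)$, and all but $o(p)$ have degree $k$. At most $s+1+o(p)$ of them are boundary vertices. So the set $L$ of its vertices that are low in $G$ has size at least $p-o(p)$, and their outside neighbor lies in $U$.

By Lemma~\ref{clique}, $Y=K\setminus L$ has at least $s+1$ vertices, each with at least $p-o(p)$ neighbors in $T$. So, for every coloring, the core contains all colors of $Y$. By \eqref{cheap}, it contains no others, and $s(W_\ell)=0$. Thus edges from $T$ to the colors of $L$ are lost, and Lemma~\ref{generic} applies. The resulting coloring contradicts Lemma~\ref{last}.
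\end{proof}

\begin{lemma}\label{smalls}
It is not the case that $s=o(k)$.
\end{lemma}
\begin{proof}
Suppose that $s=o(k)$. By Lemma~\ref{lowclique}, $G$ has a good pair. By Lemma~\ref{goodpair}, identifying it gives a tight rooted piece. By Corollary~\ref{leaf} and Lemma~\ref{transfer}, $G$ has a $k$-clique $K$ whose set $Y$ of non-low vertices has size $O(s)$. Let $z$ be the outside neighbor of its low vertices. Joining $z$ to $Y$ gives a cheap star split $W_0=K_{k+1}$. Take a longest chain from it.

By Lemma~\ref{clique}, each $y\in Y$ has degree at least $2k-o(k)$, so some step uses an edge at $y$. Let $Y_i$ consist of the vertices for which this first happens in step $i$. Then $|Y_i|\le x_i$, and the vertices of $Y_\ell$ have $o(p)$ neighbors in $U\setminus K$. Every coloring has at most $x_\ell+\lambda=o(p)$ colors on boundary vertices. So we may make the last step with the coloring that Lemma~\ref{generic} gives for $Y_\ell$. We have
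\[D<|Y|-\ell=\sum(|Y_i|-1)\le\sum(x_i-1)\le s.\]
Hence $s(W_i)=0$ for all $i$. By Lemma~\ref{last}, $x_\ell\ge2$ and $|Y_\ell|<x_\ell$. Thus $D<s-1$, and only one summand of \eqref{cheap} is nonzero. So all earlier cores have size $1$, contrary to Lemma~\ref{penult}.
\end{proof}

\begin{lemma}\label{nocheap}
If $s=\Omega(k)$, then $G$ has no cheap split.
\end{lemma}
\begin{proof}
Consider a longest chain from a cheap split. Since $D<s-1$, exactly one summand of \eqref{cheap} is nonzero. By Lemma~\ref{last}, it belongs to the last step. By Lemma~\ref{penult}, $\ell=1$ and the split is not a star split. Thus $G$ has no cheap star split, and Lemma~\ref{clique} applies to all cliques of size $k-o(p)$. In particular, no such clique is low.

The piece $W_0$ is tight. If $x_1=1$, then Lemmas~\ref{lowclique} and~\ref{transfer} give a low clique of size $k-o(p)$ in $G$. So $x_1=s+1$, and $W_1$ is tight.

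Suppose that $W_1\ne K_{k+1}$. Then it has two disjoint low cliques of size $k-o(p)$. If such a clique has more than $2\lambda$ core vertices, one of them is adjacent to the whole core, so the clique contains all but $o(p)$ core vertices. This cannot hold for both cliques, and the other one gives a low clique of size $k-o(p)$ in $G$.

So $W_1=K_{k+1}$, and at most $p(s+1)+\lambda$ edges leave $T$. Since $q\ge2$, we have $W_0\ne K_{k+1}$. Hence $G[U]$ has two disjoint cliques of size $k-o(p)$ whose vertices have degree $k$ in $G[U]$. Each contains at least $p-o(p)$ low vertices of $G$. By Lemma~\ref{clique}, each also contains at least $s-o(p)$ vertices with at least $p-o(p)$ neighbors in $T$. So at least $(2-o(1))ps$ edges leave $T$, a contradiction.
\end{proof}

\subsection{The case $p=o(k)$}\label{sec:sublinear}

\begin{lemma}\label{sublinear}
Suppose that $p=o(k)$ and $n\le k^{2-c/100}$, and let $\Delta=4\sqrt\Gamma$, with $\Gamma$ computed for $G$. Then $q\Delta\ne o(k)$. If $p>k^c$, then $G$ has a cheap split.
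\end{lemma}
\begin{proof}
By \eqref{degsum}, $\Delta=o(k)$. Take $Y,S_1,\dots,S_t$ from Lemma~\ref{partition}. Counting vertices gives $t=q$ and $p\le\Delta$.

Each $y\in Y$ misses fewer than $5\Delta$ vertices of some $S_i$. Otherwise color $G-y$, give $y$ a color absent from $Y$, erase that color from the cliques, and restore it by Lemma~\ref{ABZ}(i). Add each $y$ to such a clique, obtaining a partition $Q_1,\dots,Q_q$. Let $J=O(k\Delta)$ be the number of edges between its parts. Let $Z\subseteq Y$ be the set of vertices with at least $k/10$ neighbors in other parts. Put $R_i=Q_i\setminus Z$, and let $j_ik$ be the number of edges leaving $R_i$. Then $|Z|+\sum j_i=O(J/k)$.

We claim that $G[R_i]$ has chromatic number and minimum degree at least $k-10j_i$. The \emph{weight} of a color class inside or outside $R_i$ is the number of edges leaving $R_i$ that it meets. Suppose that $k-o(k)$ colors have weight at most $k/3$ on both sides. Then, by Hall's theorem, they can be permuted inside $R_i$ so that none of them is in a conflict.

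If $\chi(G[R_i])<k-10j_i$, color both sides. Using at most $5j_i$ more colors, split the inner classes into classes of weight at most $k/3$. Avoid the at most $5j_i$ colors of outer weight above $k/5$, and permute. If $v$ has fewer than $k-10j_i$ neighbors in $R_i$, color $G-v$. Give $v$ a color that is absent from these neighbors and has weight at most $k/5$ on both sides, and permute. Either way we have colored $G$, which proves the claim.

Put $P_i=|R_i|-k+10j_i\ge0$, so that $\sum P_i\le p+O(J/k)$. The complement of $G[R_i]$ has no matching with more than $P_i$ edges, and its maximum degree is at most $P_i-1$. By Vizing's theorem, it has at most $P_i^2$ edges. Each vertex of $Z$ has at least $k-6\Delta$ neighbors in its clique $S_i$. Therefore
\[m\ge\sum_i\Big(\binom{|R_i|}2-P_i^2\Big)+|Z|(k-6\Delta)+J\ge q\binom k2+k(p+1)-\frac{p^2}2+J-O\Big(\frac{\Delta J}k\Big).\]
On the other hand, $m\le q\binom k2+q(k-1)+kp-\binom p2$. Hence $J\le(q-1)k+O(q\Delta)$. If $q\Delta=o(k)$, then fewer than $2k-2$ edges leave some $Q_i$, contrary to Lemma~\ref{cut}.

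So $q\to\infty$. Let $p>k^c$, and choose $i$ with $j_i=O(1)$ and $P_i=O(1+p/q)=o(p)$. Take $u\in R_i$ with $O(1)$ neighbors outside $R_i$, and an edge $uw$. If $|R_i|\ge k+3$, then a coloring of $G-uw$ repeats a color on $R_i\setminus\{u,w\}$, contrary to Lemma~\ref{common}. So $P_i=O(1)$, and deleting $O(1)$ vertices from $R_i$ leaves a clique that is left by $O(k)$ edges. Now apply Lemma~\ref{local} with $j=\log k$.
\end{proof}

\subsection{The case when $p$ and $s$ are both linear}\label{sec:linear}

Given a partial coloring, say that a set $\mathcal C$ of colors \emph{absorbs} a vertex $u$ if $u$ and the vertices with colors in $\mathcal C$ induce a $|\mathcal C|$-colorable graph. Say that $u$ is \emph{$\{a,b\}$-linked} in a set $A$ if it lies on an odd cycle whose other vertices are in $A$ and have colors $a$ and $b$.

\begin{lemma}\label{frozen}
For all $C,\varepsilon>0$ there is $K$ such that the following holds for large $k$. Let $H$ be any graph with at most $Ck$ vertices, and let $H-v$ be colored so that at most half of the $K$-sets of colors absorb $v$. Then there is a set $A\subseteq V(H-v)$, containing every $k$-clique of $H-v$, such that $v$ and all but $\varepsilon k$ vertices of $A$ are $\{a,b\}$-linked in $A$ for all but $\varepsilon k^2$ pairs $\{a,b\}$.
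\end{lemma}
\begin{proof}
Choose rapidly increasing constants $K_0,\dots,K_r=K$, where $r=\lceil C/\varepsilon\rceil$. Let $A_i$ be the set of vertices absorbed by at most half of the $K_i$-sets. These sets decrease, and they contain $v$ and all $k$-cliques of $H-v$. Choose $i$ with $|A_i\setminus A_{i+1}|\le\varepsilon k$, and put $A=A_i\setminus\{v\}$.

Suppose that $u\in A_{i+1}$ is not linked for $\varepsilon k^2$ pairs. For at least half of these pairs, the two color classes have at most $4C/\varepsilon$ vertices together. Reveal a random $K_{i+1}$-set gradually. With probability at least $0.9$, we find such a pair $\{a,b\}$ among a bounded number of disjoint pairs. Then, with probability at least $0.9$, we find among boundedly many further disjoint $K_i$-sets a separate absorbing set for each vertex outside $A$ with color $a$ or $b$. The remaining vertices of these two colors form a bipartite graph with $u$. So the whole set absorbs $u$, contrary to $u\in A_{i+1}$.
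\end{proof}

For the rest of this subsection, assume that $p/k\to\pi\in(0,1)$ and $n\le k^{2-c/100}$.

\begin{lemma}\label{structure}
All but $o(k)$ vertices can be partitioned into sets $B,S_1,\dots,S_t$, with $|B|=(1-\pi)k+o(k)$, $|S_1|,|S_2|=\pi k+o(k)$, and $|S_i|=k+o(k)$ for $i\ge3$, such that $G$ differs in $o(k^2)$ pairs from the union of the complete graphs on $S_1\cup B$, $S_2\cup B$, $S_3,\dots,S_t$.
\end{lemma}
\begin{proof}
Put $g(j)=\big(kj+r(k-r)\big)/2$, where $r$ is the residue of $j$. Let $\|j\|$ be the distance from $j$ to $k\mathbb Z$. Then $m\le g(n)+o(k^2)$ and
\begin{equation}\label{gg}
g(i)+g(j)-g(i+j)\ge\|i\|\,\|j\|.
\end{equation}

\emph{Step 1: ordering the vertices.} Fix a small $\delta>0$. Partition $V$ into cliques with $O(k^2)$ edges between them. Only $O(k)$ vertices lie in cliques of size less than $k/2$. For each other clique $Q$, let $j_Qk$ be the number of edges leaving it. Then $k+1-|Q|\le2j_Q$ and $\sum j_Q=O(k)$.

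Order these cliques by decreasing $j_Q$. Along a subsequence, there are a constant $N$ and a function $N'\to\infty$ such that the cliques in positions $N+1,\dots,N'$ have $\sum j_Q\le\delta k$. Call these cliques \emph{initial}. The later cliques have $j_Q=o(k)$. In each later clique $Q$, the vertices with at most $\delta k/20$ outside neighbors form a \emph{block} $S_Q$, and $|Q\setminus S_Q|\le20j_Q/\delta$. Let $J$ be the set of vertices in no block and no initial clique. Then $|J|+k\le Ck$ for a constant $C=C(\delta)$. Take $K$ from Lemma~\ref{frozen}, with $\varepsilon$ sufficiently small in terms of $\delta$ and $C$, and put $M=\lceil2CK\rceil+1$.

We partition $V$ into a sequence of \emph{parts}. The \emph{value} of a part is the number of edges inside it or joining it to earlier parts. Begin with the initial cliques, each of which has value at least $g(|Q|)-O(j_Qk)$.

Let $U\ne V$ be the union of the parts chosen so far. Color $G[U]$ and contract its classes to a clique $X$ of size $k$, with a vertex for every color. The resulting graph $H$ is not colorable. Form $H^+$ from $H[X\cup(J\setminus U)]$ by joining, for each remaining block $S_Q$, all pairs of vertices that have at least $\delta k/(2M)$ neighbors in $S_Q$. There are $O_\delta(j_Q)$ such vertices. Over the whole process, only $O_\delta(\sum j_Q^2)=o(k^2)$ added edges meet the part being chosen, and we ignore them in the estimates below. Use the first of the following rules that applies.

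(a) \emph{For some remaining block $S_Q$, at least $k+1-|S_Q|$ vertices of $H-S_Q$ miss at most $\delta k$ of its vertices.} Add $k+1-|Q|$ of these vertices to the image of $Q$. This gives a $(k+1)$-set $A$ with at most $4\delta j_Qk$ nonadjacent pairs. The next part is $A\setminus X$. Its size is $k-o(k)$, and its value is at least $g(|A\setminus X|)-4\delta j_Qk-O(k)$.

(b) \emph{Some $v\in J\setminus U$ has at least $(1-\delta/C)k$ neighbors in $X$ in $H^+$.} The next part is $\{v\}$.

(c) \emph{Otherwise.} Then $H^+$ has no coloring with classes of size at most $M$. Indeed, in such a coloring the colors not used on the vertices counted in (a) are open for $S_Q$, with $\Delta=\delta k/10$. So Lemma~\ref{ABZ}(ii) would color $H$. Take a maximal induced subgraph of $H^+$ that contains $X$ and has such a coloring, and a vertex $v$ outside it. A set of colors with fewer than $M$ vertices cannot absorb $v$. So Lemma~\ref{frozen} gives a set $A\supseteq X$. The next part is $A\setminus X$, and we call it \emph{frozen}.

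Since (b) does not apply, a frozen part has at least $\delta k/(2C)$ vertices. So the number of frozen parts is bounded independently of $\varepsilon$. Let $n_a$ be the number of vertices of color $a$ in a frozen part. Its \emph{layers} are the nonempty sets $\{a:n_a\ge i\}$, for $i\ge1$. Apart from the exceptions in Lemma~\ref{frozen}, every vertex of $A$ has a neighbor in $A$ of every other color. So, up to these exceptions, the value of the part is at least
\[\sum_{a<b}\max\{n_a,n_b\}=\sum_{\text{layers }\Lambda}\big(g(|\Lambda|)-|\Lambda|/2\big).\]

\emph{Step 2: counting.} Let $m_1,m_2,\dots$ be the sizes of all layers and all non-frozen parts. They add up to $n$, and $m\ge\sum g(m_i)-O(\delta k^2)$ with an absolute implied constant. Now let $\delta\to0$ slowly. By \eqref{gg}, all our estimates hold with equality up to a total error of $o(k^2)$.

Moreover, $\sum\|m_i\|=o(k)$ after one term is omitted. Otherwise we could form two disjoint groups of terms whose sums are at distance $\Omega(k)$ from $k\mathbb Z$, contrary to \eqref{gg}. The omitted term is a layer of size $\pi k+o(k)$. In the part that contains it, call its colors \emph{major} and the other colors \emph{minor}. In all other frozen parts, call every color major.

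\emph{Step 3: the frozen parts.} All errors in this step are totals over the graphs $H[A]$ from (c). By Step 2, deleting $o(k^2)$ edges leaves the following. Two colors of the same type induce a matching. A major and a minor color induce a matching and at most one path of length two, whose center is minor.

Consider a linking cycle through $u$ that is not a triangle of the remaining graph. One of its first four edges was deleted or added, and each such edge accounts for $O(k)$ triples $(u,a,b)$. So for all but $o(k^3)$ triples, $u$ lies in a remaining triangle with vertices of colors $a$ and $b$.

Consider the graph formed by the remaining edges between vertices of the same type. It has $o(k^3)$ induced paths of length two. So, for some $\zeta=o(1)$, all but $o(k^2)$ of its edges $uw$ are \emph{close}, meaning that $|N[u]\triangle N[w]|\le\zeta k$. Discard the $o(k)$ vertices that lack a close edge to more than $\zeta k$ colors of their type. Two vertices joined by a path of three close edges are then also joined by a path of two. Hence any two vertices in a component of close edges have almost equal neighborhoods. Up to $o(k^2)$ pairs, the components are therefore cliques with no edges between them. Their sizes are within $o(k)$ of the number of colors of their type.

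In the part with minor colors, the triangles show that the minor neighbors of a major vertex lie in one minor clique, and that adjacent major vertices have the same minor neighbors, with $o(k^2)$ exceptional edges. So each major clique is almost completely joined to one minor clique. Every minor clique is used in this way, and there is exactly one more major clique than there are minor cliques. Hence one minor clique is used twice. Let $P$ be one of its two major cliques, chosen to be almost disjoint from $X$, and discard from it the vertices of $X$.

In each graph $H[A]$, the set $X$ almost coincides with one of the resulting cliques of size $k+o(k)$. Together with Step 2, this shows that $G-P$ differs in $o(k^2)$ pairs from a disjoint union of $o(k)$ isolated vertices and cliques of size $k+o(k)$, which we call \emph{cells}. Moreover, up to $o(k^2)$ pairs, $P$ is a clique whose vertices have degree $k$.

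\emph{Step 4: the neighbors of $P$.} Choose $v\in P$ with $|N(v)\cup P|=k+o(k)$, and color $G-v$. Let $N^*$ be the set of neighbors of $v$ whose color occurs only once on $N(v)\cup P$. It has $k-o(k)$ vertices. Any two of them are joined by a two-colored path, since otherwise a Kempe swap frees a color for $v$.

For all but $o(k^2)$ pairs of colors, each edge with these colors meets $P$ or lies in a cell. So almost all of $N^*\setminus P$ lies in one cell $Q$. Also, for almost all pairs $u\in N^*\cap P$ and $w\in N^*\cap Q$, the vertex $u$ has a neighbor in $Q$ with the color of $w$. If $Q$ has all but $o(k)$ colors, this neighbor is almost always $w$, and we put $B=N^*\cap Q$.

Otherwise the colors of a set $P'\subseteq N^*\cap P$ of size $\Omega(k)$ are absent from $Q$. Let $B$ be the set of vertices of $Q$ whose closed neighborhood has all $k$ colors. Up to $o(k^2)$ pairs, $B$ is completely joined to $P'$, so $|B|\le(1-\pi)k+o(k)$. For $u\in N^*\cap P$, move the color of $u$ to $v$. Each neighbor of $u$ whose color is now unique in $N(u)$ sees all colors, since otherwise $G$ is colorable. Hence almost every $u\in P$ has $(1-\pi)k-o(k)$ neighbors in $B$.

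In both cases, take $S_1=P$ and $S_2=Q\setminus B$, and let $S_3,\dots,S_t$ be the other cells.
\end{proof}

\begin{lemma}\label{linear}
The graph $G$ has an $o(k)$-split.
\end{lemma}
\begin{proof}
Suppose that there is no $\eta k$-split, for a fixed $\eta>0$. Then nonadjacent vertices $u,y$ satisfy $|N(u)\setminus N(y)|>\eta k$, since we could otherwise delete $u$ and join $y$ to $N(u)$.

In Lemma~\ref{structure}, move the uncovered vertices and those with many exceptional pairs to a set $Y$. For some $\Delta=o(k)$, we get $|Y|\le\Delta$, and each other vertex has its prescribed neighborhood up to $\Delta$ vertices. It follows that $S_1\cup B$, $S_2\cup B$, $S_3,\dots,S_t$ are cliques. Since $q\ge2$, we have $t\ge3$.

Let $Y_0$ consist of the vertices of $Y$ that miss more than $3\Delta$ vertices of $B$. Put $Z_i=(Y\setminus Y_0)\cup B$ for $i\le2$, and $Z_i=Y\cup B$ for $i\ge3$. Let $A_i$ be the set of vertices of $Z_i$ that are complete to $S_i$. Every other vertex of $Z_i$ misses at least $\eta k/2$ vertices of $S_i$.

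Call $S_i$ \emph{full} if $|S_i|+|A_i|\ge k+1$. Every vertex $u$ of a full clique is low. Otherwise choose $k$ neighbors of $u$ in $S_i\cup A_i$ and a further neighbor $w$. A coloring of $G-uw$ repeats a color on these $k$ vertices, contrary to Lemma~\ref{common}. So full cliques have $|S_i|+|A_i|=k+1$. By Lemma~\ref{clique}, only $S_1$ and $S_2$ can be full.

Color $G[Y\cup B\cup S_1\cup S_2]$. For each full $S_i$, select a pair of equally colored vertices in $A_i$. Now color $Y\cup B$ afresh. Keep each selected pair monochromatic. Give each vertex of $Y_0$ the color of its own unselected non-neighbor in $B$. Let there be no other repetitions.

At least $|S_i|$ colors are absent from $A_i$. By Lemma~\ref{ABZ}(ii), for some $i$ one of them is not open for $S_i$. Its class must come from the selected pairs, so it has at most three vertices. One of these, $z$, has $\Omega(k)$ neighbors in $S_i$. Note that $z\notin A_i\cup Y_0$.

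Join $z$ to all of $Y\cup B$, which adds at most $4\Delta$ edges, and delete its edges to $S_i$. Suppose that the new graph is colorable. The color of $z$ is then open for every $S_j$ in which $z$ has a non-neighbor in $G$. Erase this color from $S_i$ and restore it by Lemma~\ref{ABZ}(i), obtaining a coloring of $G$. So the new graph is not colorable. It has fewer than $m$ edges, and so it contains a $4\Delta$-split.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{main}}\label{sec:finish}

Suppose that $p>k^c$. By Lemmas~\ref{smalls} and~\ref{nocheap}, we may assume that $s=\Omega(k)$ and that there is no cheap split. If $n\ge k^{2-c/100}$, then Lemmas~\ref{partition} and~\ref{local}, with $j=k^{c/50}$, give a cheap split. Otherwise Lemma~\ref{sublinear} or Lemma~\ref{linear} gives one. So from now on $p\le k^c$.

In the chains below, $D=o(k)$ and the terms of the defect have a sum with residue at most $p+1$. By Lemma~\ref{defect}(iii), their residues add up without overflow. In particular, each core has size $1$ or is \emph{big}, meaning that its size is $k+1-a$ with $1\le a\le p+1$.

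\begin{lemma}\label{sqrt}
The graph $G$ has a low clique of size at least $\sqrt k$.
\end{lemma}
\begin{proof}
Put $b=k^{25c}$, $N=11p+1$, and $R=k^{28c}$. We prove the following by induction on $d\le p$.

\medskip\emph{Let $H$ be critical with $|H|\le n$, $p(H)=d$, and $\sur(H)\le(p-d)Nb$. Suppose that at most $5(p-d)k$ vertices are marked, and that every low clique has fewer than $(p-d+1)\sqrt k$ unmarked vertices. Then $|H|\le2Nk(Rd+1)$.}\medskip

If the lemma fails, this gives $n\le k^{1+31c}$. Then $q\sqrt\Gamma=o(k)$, contrary to Lemma~\ref{sublinear}.

Start with the list consisting of $H$. Repeatedly replace a member with more than $2k$ vertices by the pieces of a chain from a $b$-reduction. Such a reduction exists by \eqref{degsum} and Lemmas~\ref{partition} and~\ref{local}, with $j=k^{2c}$. Stop when a big core appears, or the list has at least $N$ members, or no member can be replaced.

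A split raises the total surplus by at most $b$, and any other reduction lowers it. So the total surplus stays at most $(p-d+1)Nb$. By \eqref{M}, the number of replacements, the length of the list, and each $\ell+\lambda$ are at most $R$. Hence, apart from the effect of big cores, repeated use of Lemma~\ref{transfer} removes $O(R^2)<\sqrt k$ vertices from a clique.

Suppose that no big core appears. All but $d$ members are tight, and they give disjoint low cliques of size $k-o(k)$ in $H$. Each of these has at least $k/2$ marked vertices. So there are fewer than $N$ members, all with at most $2k$ vertices, and we are done.

Suppose that a big core appears. Then the values $p(W)$ of the members add up to at most $d-1$. It suffices to apply the induction hypothesis to each member and to add the bounds. Members inherit the marks of $H$. Treat the last chain backwards. If a step has a big core of size $k+1-a$, mark this core in its piece $W$. After treating $W$, mark the ends in earlier pieces of all edges used by the step. Once the number of marks is checked, the induction hypothesis applies to $W$ and gives $|W|\le k^{1+31c}$.

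To count the new marks, let $\mu$ be the number of marked vertices of $W$ outside its core. By Lemma~\ref{partition}, $W$ is a union of at most $k^{32c}$ cliques. So it has at most $\mu+2k$ low vertices. By \eqref{degsum},
\[\sum_{v\in V(W)}\max\{\deg(v)-k-1,0\}\le\mu+2k+kp(W)+2R.\]
Thus at most $\mu+5k(p(W)+a)$ edges leave the core. So the number of marks on the untreated pieces rises by at most $5k(p(W)+a)$. The values $p(W)$ and $a$ add up to $d$. Hence every member $W$ has at most $5(p-p(W))k$ marks when it is treated, as required.
\end{proof}

Choose a worst graph $G$ of order $n$, a low clique $L_0$ of size at least $\sqrt k$, and $v\in L_0$ so that the twin class $L$ of $v$ is as large as possible. Take $y\in L_0\setminus L$ if there is such a vertex, and any $y\in N(v)\setminus L$ otherwise. Clone. Case (C1) is impossible: in the first case $y$ is low, and in the second $|L|>p$. So $y\notin U_0$. Every chain from this cloning satisfies
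\begin{equation}\label{final}
\sum\sur(W_i)+\ell+\lambda+D\le p,
\end{equation}
strictly if all pieces are small. The residues of the terms of the defect add up to $p+1$. Since $y$ is complete to $L_0\setminus\{y\}\subseteq U_0$, the step that adds $y$ has a big core. Recall from Lemma~\ref{clique} that
\begin{equation}\label{nok}
\text{no $k$-clique of $G$ has more than $p$ low vertices.}
\end{equation}

Suppose that a second term has nonzero residue. Then $D\ge p-1$, so $\ell=1$ and one of the two pieces is worst. The graph $W_0$ has a low clique of size at least $\sqrt k$ that contains $v$, and the twin class of $v$ in $W_0$ is larger than $L$. Since $p(W_0)\le p$, the choice of $G$ shows that $W_0$ is not worst. So $W_1$ is large, and $|W_0|=k+1+d$ with $d\le p$. Each low vertex of $W_0$ misses $d$ vertices, so $d\sqrt k\le d^2+1$ by Theorem~\ref{Gallai}. Thus $d=0$, and $U_0$ contradicts \eqref{nok}.

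Hence all pieces are tight, one core has size $k-p$, and the other cores have size $1$. If $x_\ell=1$, then a leaf of $W_\ell$ avoiding its core contradicts \eqref{nok}. So the last core $X$ has size $k-p$. Put $U=U_{\ell-1}$ and $T=V\setminus U$.

\medskip\textsc{Case 1:} $W_\ell\ne K_{k+1}$. Corollary~\ref{leaf}(ii) gives a cut of $W_\ell$ with $k+O(p^2)$ edges. Since $X$ misses at most $p$ edges, one side $A$ has at most one vertex in $X$. If it has none, then $A$ contradicts Lemma~\ref{cut}.

So let $A\cap X=\{z\}$. All but $O(p^2)$ cut edges meet $z$. Join $z$ to the other ends of cut edges in $A$. The resulting graph on $A$ is not colorable. Otherwise combine its coloring with a coloring of $W_\ell-(A\setminus\{z\})$ that agrees at $z$, and permute the other colors to avoid the $O(p^2)$ possible conflicts. Thus $W_\ell$ has an $O(p^2)$-split that is rooted at $z$. In a chain from it, all pieces are tight and all cores have size $1$. By Corollary~\ref{leaf}(i) and Lemma~\ref{transfer}, $T$ contains a $k$-clique with $k-o(k)$ low vertices, contrary to \eqref{nok}.

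\medskip\textsc{Case 2:} $W_\ell=K_{k+1}$. Then $|T|=p+1$. The piece $W_{\ell-1}$ is rooted, so Corollary~\ref{leaf}(i) gives a $k$-clique $K\subseteq U$ with $k+O(p^2)$ edges to $U\setminus K$. By \eqref{final}, every coloring of $G[U]$ has at most $p$ repetitions of colors on the neighborhood of any $w\in T$.

Suppose that some $w\in T$ has at least $k^{0.6}$ neighbors in each of $K$ and $U\setminus K$. Fix a coloring. Only $k+O(p^2)$ pairs of colors occur on edges between $K$ and $U\setminus K$. So we can greedily choose $p+1$ disjoint other pairs $\{a,b\}$ such that $w$ sees $a$ in $K$ and $b$ in $U\setminus K$. Swapping each of these pairs on $K$ gives a coloring with $p+1$ repetitions, which is impossible.

Hence we can add each vertex of $T$ to $K$ or to $U\setminus K$ so as to obtain a cut of $G$ with $k+o(k)$ edges. Both sides have at least $k$ vertices, since $q\ge2$. This contradicts Lemma~\ref{cut} and completes the proof of Theorem~\ref{main}. \qed

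\section{Concluding remarks}

The proof uses a limiting argument and gives no useful value of $k_0$. Thus Conjecture~\ref{Ore} remains open for finitely many $k$, the first of which is $k=5$.

Our reductions identify vertices and permute colors, so they do not apply to list coloring. Dirac's bound and its extremal graphs do carry over to that setting \cite{KS2,BK}, which suggests the following question.

\begin{problem}
Let $G$ be a graph that is not $k$-list-colorable, while all its proper subgraphs are. Must $G$ satisfy the bound of Theorem~\ref{main}?
\end{problem}

\end{document}
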